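# A Garland–Cheeger vanishing theorem for groups acting on weighted complexes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let a unimodular group act cocompactly on a weighted $n$-dimensional simplicial complex with connected links. Suppose the complex has an invariant piecewise spherical metric in which every codimension-two simplex has a compact stabilizer and has as its link a finite metric graph with spectral gap at least 1. We prove that the equivariant cohomology with unitary coefficients vanishes in all degrees $0<j<n$, and we deduce property (T) and its higher versions. The complex need not be locally finite or partite, and its simplices may have different shapes. The theorem weakens the hypothesis and strengthens the conclusion of Oppenheim's vanishing theorem. It also contains the cosine-matrix vanishing criterion of Grinbaum-Reizis and Oppenheim, and Cheeger's theorem on positively curved pseudomanifolds.

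## 1. Introduction

### 1.1 Setting

Fix integers $n\ge 2$ and $0\le r\le n-2$. We call $(X,\Gamma,m)$ *admissible* if the following hold.

* $X$ is a pure $n$-dimensional simplicial complex, and $X$ and all its links $X_\sigma$ of positive dimension are connected.
* $\Gamma$ is a locally compact unimodular group acting simplicially, with open stabilizers and finitely many orbits of simplices. Every $r$-simplex $\sigma$ has a finite link and a compact pointwise stabilizer $\Gamma_\sigma$.
* $m$ is a positive invariant function on the $n$-simplices.

This is the setting of [O1], without the assumption that $X$ is contractible. We call $n$-simplices *chambers* and $(n-2)$-simplices *hinges*. We write $\tau uv$ for $\tau\cup\{u,v\}$.

Throughout, $\rho$ is a continuous unitary representation of $\Gamma$ on a Hilbert space $\mathcal H$. We write $H^*(X,\rho)$ for the cohomology of the equivariant alternating $\mathcal H$-valued cochains, and $H_c^*(\Gamma,\rho)$ for continuous cohomology.

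For $\dim\sigma\ge r$, let $m(\sigma)$ be the total weight of the chambers containing $\sigma$. For $r\le\dim\tau\le n-2$, let $\nu(\tau)$ be the second largest eigenvalue of the random walk on the 1-skeleton of $X_\tau$ with edge weights $m(\tau uv)$.

### 1.2 Previous results

**(a) A uniform spectral bound.** Building on Garland [Ga], Ballmann–Świątkowski [BŚ] and Żuk [Z], Oppenheim [O1, Theorem 1.1] proved the following for contractible $X$. Let $r<k\le n-1$, and suppose $\nu(\tau)<1/(k+1)$ for all $(k-1)$-simplices. (In his normalization this reads $\lambda(X_\tau)>k(n-k)/(k+1)$.) Then $H^j(X,\rho)=0$ for $r<j\le k$, and $\Gamma$ has property (T). See [Ma] for a recent application.

**(b) Partite complexes.** Suppose $X$ is $(n+1)$-partite and $\Gamma$ preserves types. Let $\nu_{ij}$ be an upper bound for $\nu$ on the hinges missing the types $i,j$. The *cosine matrix* has diagonal entries $1$ and off-diagonal entries $-\nu_{ij}$.

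Following [DJ, EJ, Ka], Grinbaum-Reizis and Oppenheim [GO, Theorem 1.6] treated the case where this matrix is positive definite, $\Gamma$ is chamber-transitive, and $X$ and its links are finite or contractible. They proved $H^j(X,\rho)=0$ for $0<j<n$ and $H_c^j(\Gamma,\rho)=0$ for $0<j<n-r$. For property (T), transitivity was removed in [O3]. Related spectral gap theorems for finite partite complexes appear in [LLO, CL].

**(c) Dimension two.** Żuk [Z] needs only $\nu(u)+\nu(v)<1$ on each edge. Oppenheim [O2] weakened this to an averaged condition on each triangle. He also gave a triangle-by-triangle cosine criterion, with $\nu$ replaced by a different, non-spectral invariant.

**(d) Metric conditions.** Cheeger [Ch] proved that a closed normal piecewise Euclidean pseudomanifold with all cone angles less than $2\pi$ has no real cohomology in degrees $0<j<n$. For locally finite branching complexes, Daskalopoulos and Mese [DM1, DM2] used eigenvalues of metric links to prove rigidity of harmonic maps. This allows nonlinear targets, but corresponds to degree one.

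### 1.3 New results

An *invariant piecewise spherical (Euclidean) metric* is an invariant choice of edge lengths making every chamber a nondegenerate spherical (Euclidean) simplex. The link $G=X_\tau$ of a hinge is then a weighted metric graph. Its edge $e=uv$ has weight $m_e=m(\tau uv)$, and its length $\theta_e$ is the dihedral angle of $\tau uv$ at $\tau$. Put $\int_G=\sum_e m_e\int_e$ and

$$\Lambda(G)=\inf_f\frac{\int_G|f'|^2}{\min_{c\in\mathbb R}\int_G|f-c|^2},$$

where $f$ runs over nonconstant continuous piecewise $C^1$ real functions.

**Theorem A.** *Let $(X,\Gamma,m)$ be admissible. Suppose $X$ has an invariant metric of one of the following kinds:*

* **(S)** *piecewise spherical, with $\Lambda(X_\tau)\ge1$ for every hinge $\tau$;*
* **(E)** *piecewise Euclidean, with $\Lambda(X_\tau)>1$ for every hinge $\tau$.*

*Then the following hold for every $\rho$.*

1. *$H^j(X,\rho)=0$ for $1\le j\le n-1$.*
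2. *$\Gamma$ has property (T).*
3. *Let $1\le\ell\le n-r-1$. Suppose $X$ and the links of all simplices of dimension less than $r$ have zero reduced real homology in degrees less than $\ell$. Then $H_c^j(\Gamma,\rho)=0$ for $1\le j\le\ell$.*

The conclusion of (3) is property $[T_\ell]$ of Bader and Sauer [BS]. Finite links satisfy the hypothesis of (3) automatically, by (1) applied to them with the trivial group.

The first corollary, with $a\equiv1$, has exactly the spectral hypothesis of (a).

**Corollary B.** *Let $(X,\Gamma,m)$ be admissible and $r<k\le n-1$. Let $a$ be a positive invariant function on the vertices, and put $a(\sigma)=\sum_{v\in\sigma}a_v$. Suppose that*
$$\nu(\tau)<\sqrt{\frac{a_ua_v}{a(\tau u)\,a(\tau v)}}$$
*for every $(k-1)$-simplex $\tau$ and every edge $uv$ of $X_\tau$. Then $\Gamma$ has property (T), and $H^j(X,\rho)=0$ for all $1\le j\le k$.*

*If moreover $X$ and the links of simplices of dimension less than $r$ have zero reduced real homology in degrees less than $k-r$, then $H_c^j(\Gamma,\rho)=0$ for $1\le j\le k-r$.*

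Thus the restriction $j>r$ in [O1] is unnecessary. When $r>0$, [O1] obtains vanishing of group cohomology only in degree one. The range obtained here is optimal (Section 8).

**Corollary C.** *If $(X,\Gamma,m)$ is admissible, $X$ is partite, $\Gamma$ preserves types and the cosine matrix is positive definite, then (1)–(3) hold. Chamber-transitivity is not needed.*

**Corollary D.** *Let $(X,\Gamma,m)$ be admissible with $n=2$. If every triangle $uvw$ satisfies*
$$\arccos\nu(u)+\arccos\nu(v)+\arccos\nu(w)>\pi,$$
*then $H^1(X,\rho)=0$ and $\Gamma$ has property (T).*

For example, consider a triangle with eigenvalues $(1-\varepsilon,x,x)$. The eigenvalue criteria in (c) require $x<\varepsilon$. Corollary D requires only $x<\sqrt{\varepsilon/2}$.

A circle of length $\theta$ has $\Lambda=(2\pi/\theta)^2$, so Cheeger's result in (d) is the case of Theorem A with trivial $\Gamma$, constant $m$ and no branching. Results (a) and (b) correspond to metrics in which all top simplices are congruent. To my knowledge, Theorem A is the first vanishing theorem in all intermediate degrees that allows both branching and arbitrary shapes.

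### 1.4 Method and credits

We pass to a subdivision dual to a weighted Voronoi diagram, and use the volumes of the Voronoi faces as weights in Garland's method. The local estimate we need becomes an Alexandrov–Fenchel inequality with Hilbert coefficients.

Several ideas come from earlier work. Truncated cones of the kind used below are the normal complexes of Nathanson and Ross (see [NOR]). Scalar Alexandrov–Fenchel inequalities are reduced to codimension two in [BL, NOR], and this reduction is connected to spectral descent in [LLO]. Our inductive step follows the descent in [O1] and the Bochner argument of [SvH].

The new steps are the subdivision, which supplies positive weights for an arbitrary metric, the inequality with coefficients, and the identity (8), which converts it into vanishing of cohomology.

## 2. Metric graphs and the corollaries

Reparametrizing edges affinely shows three facts about $\Lambda$. It is continuous in the edge lengths, it does not decrease when edges are shortened, and it is divided by $c^2$ when all lengths are multiplied by $c$.

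Put $\mathcal E(f)=\int_G(|f|^2-|f'|^2)$. If $\Lambda(G)\ge1$, then $\mathcal E(f)\le0$ whenever $\int_Gf=0$. Taking coordinates extends this to Hilbert-valued $f$. We always use real inner products, taking real parts if necessary.

Suppose all $\theta_e<\pi$. A function $f$ on the vertices has a unique extension $\hat f$ with $\hat f''=-\hat f$ on each edge. On $e=uv$ it is
$$\hat f(x)=\frac{f_u\sin(\theta_e-x)+f_v\sin x}{\sin\theta_e}.$$
It is positive if $f$ is positive. Integration by parts gives

$$\mathcal E(\hat f)=\sum_{e=uv}m_e\,\frac{2\langle f_u,f_v\rangle-\cos\theta_e\,(|f_u|^2+|f_v|^2)}{\sin\theta_e}.\tag{1}$$

The next lemma is essentially due to von Below [vB].

**Lemma 1.** *Let $\nu$ be the second largest eigenvalue of the weighted random walk on $G$. If $\max_e\theta_e\le\theta<\pi$ and $\nu\le\cos\theta$, then $\Lambda(G)\ge(\theta/\max_e\theta_e)^2$. In particular, $\Lambda(G)>1$ if all $\theta_e<\arccos\nu$.*

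*Proof.* By scaling and monotonicity, we may assume all lengths equal $\theta$. Given a function $f$ on $G$, subtract a constant so that its vertex values have stationary mean zero. Then $\mathcal E(\hat f)\le0$ by (1).

The function $g=f-\hat f$ vanishes at the vertices. Hence $\mathcal E(f)=\mathcal E(\hat f)+\mathcal E(g)$ by integration by parts, and $\mathcal E(g)\le0$ by Wirtinger's inequality. So $\mathcal E(f)\le 0$, which gives $\Lambda\ge1$. ∎

*Proof of Corollary B.* The $(k+1)$-skeleton of $X$, with the weights $m$, is admissible. Give the edge $uv$ the length $(1/a_u+1/a_v)^{1/2}$. A $(k+1)$-simplex $\sigma$ is then realized by the points $e_v/\sqrt{a_v}\in\mathbb R^\sigma$.

Its inward facet normals are the projections of the $e_v$ orthogonally to the vector $(\sqrt{a_v})_v$. Their Gram matrix is $\delta_{uv}-\sqrt{a_ua_v}/a(\sigma)$. So the dihedral angle of $\sigma=\tau uv$ at $\tau$ has cosine $\sqrt{a_ua_v/(a(\tau u)a(\tau v))}$.

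By Lemma 1, the skeleton satisfies (E). Passing to it changes neither $H^j(X,\rho)$ for $j\le k$ nor the homology groups in the hypothesis. Apply Theorem A. ∎

*Proof of Corollary C.* The cosine matrix is the Gram matrix of the unit facet normals of a spherical simplex with dihedral angles $\arccos\nu_{ij}$. Give every chamber this shape, respecting types. Lemma 1 gives (S). ∎

*Proof of Corollary D.* There are finitely many orbits, so we can choose invariant numbers $0<\theta_v<\arccos\nu(v)$ whose sum on each triangle exceeds $\pi$. Put $R_v=\cot(\theta_v/2)$ and give $uv$ the length $R_u+R_v$, as in Thurston's circle packing metrics.

Every triangle becomes Euclidean. If its inradius is $R$, its angle at $v$ is $\alpha_v=2\arctan(R/R_v)$. If $R\ge1$, then $\alpha_v\ge\theta_v$ at all three vertices, contradicting $\sum\alpha_v=\pi$. Hence $R<1$, and so $\alpha_v<\theta_v$ at every corner. Lemma 1 gives (E). ∎

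**Reduction of (E) to (S).** Let a Euclidean chamber have edge lengths $l_{ij}$. Define a bilinear form on a basis $v_0,\dots,v_n$ by $\langle v_i,v_j\rangle=\cos(\varepsilon l_{ij})$. As $\varepsilon\to0$, its matrix in the basis $v_0,\ (v_i-v_0)/\varepsilon$ tends to the direct sum of $(1)$ and the Euclidean Gram matrix of the edges at $v_0$.

So for small $\varepsilon$ the lengths $\varepsilon l_{ij}$ define a spherical simplex, and its dihedral angles tend to the Euclidean ones. By cocompactness and continuity of $\Lambda$, (E) yields a metric satisfying (S). **From now on we assume (S).**

## 3. Subdivisions and quotients

A subdivision will always divide each simplex into finitely many geodesic simplices. Each new chamber inherits the weight of the chamber containing it. The *carrier* $\kappa(\cdot)$ of a point or a new simplex is the smallest old simplex containing it. Write $G_\sigma$ for the setwise stabilizer of $\sigma$.

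**Lemma 2.** *If $Y$ is an invariant subdivision of $X$, then $(Y,\Gamma,m)$ is admissible and satisfies (S), and $H^*(Y,\rho)\cong H^*(X,\rho)$.*

*Proof.* Let $\sigma\in Y$ have carrier $\kappa$. Then $\Gamma_\kappa\subset\Gamma_\sigma\subset G_\kappa$. The link $Y_\sigma$, viewed as the space of unit normal directions, is the spherical join $S^{\dim\kappa-\dim\sigma-1}*X_\kappa$. Admissibility follows.

For a hinge $\sigma$ there are three cases.

* If $\dim\kappa=n-2$, the link is the weighted metric graph $X_\kappa$.
* If $\dim\kappa=n$, it is a circle of length $2\pi$ and constant weight, so $\Lambda=1$.
* If $\dim\kappa=n-1$, it consists of arcs $[0,\pi]$ with common endpoints and constant weights $m_i$.

In the last case, let $f=(f_i)$ have mean zero, and put $\bar f=\sum m_if_i/\sum m_i$. Then $\mathcal E(f)=\mathcal E(\bar f)+\mathcal E(f-\bar f)$. The function $\bar f$ has mean zero on $[0,\pi]$, and each $f_i-\bar f$ vanishes at both endpoints. Both terms are therefore nonpositive by Wirtinger's inequalities. This proves (S).

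Finally, the subdivision map $C_*(X;\mathbb R)\to C_*(Y;\mathbb R)$ is equivariant. It respects the filtrations by the skeleta of $X$, which split equivariantly in each degree. Apply $\mathrm{Hom}_\Gamma(-,\mathcal H)$. On a graded piece we obtain a sum, over orbit representatives $\sigma$, of the maps induced by
$$C_*(\sigma,\partial\sigma)\to C_*(Y|_\sigma,Y|_{\partial\sigma})$$
under the functor $\mathrm{Hom}_{G_\sigma/\Gamma_\sigma}(-,\mathcal H^{\Gamma_\sigma})$. The displayed map is a quasi-isomorphism. The functor is exact because $G_\sigma/\Gamma_\sigma$ is finite. The five lemma finishes the proof. ∎

Call an action *regular* if the vertices of each simplex lie in distinct orbits, and any two simplices with the same set of vertex orbits lie in the same orbit. The quotient is then a simplicial complex whose simplices are the orbits of simplices.

The action on the second barycentric subdivision is regular. Indeed, its simplices are chains $s_0\subsetneq\dots\subsetneq s_p$ of simplices of the first subdivision, on which $\Gamma$ preserves types. If another chain has $s_i'\in\Gamma s_i$ for all $i$, then any element taking $s_p$ to $s'_p$ takes each $s_i$ to $s_i'$.

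By Lemma 2, to prove Theorem A(1) we may assume the action on $X$ is regular. Then $K=X/\Gamma$ is a finite pure piecewise spherical complex. Give its chambers the weights

$$\bar m(\kappa)=m(\tilde\kappa)/|\Gamma_{\tilde\kappa}|,\tag{2}$$

where $\tilde\kappa$ is a lift and $|\cdot|$ is Haar measure. By unimodularity, this does not depend on the lift.

Every subdivision $L$ of $K$ lifts to an invariant subdivision $Y$ of $X$. The action on $Y$ is regular with quotient $L$. A chamber of $Y$ has the same stabilizer as its carrier, so (2) also holds for the chambers of $L$.

## 4. A volume polynomial

A simplex $\kappa$ of $K$ is the set of unit vectors of a simplicial cone $C_\kappa$ spanning a Euclidean space $E_\kappa$. Inclusions of faces induce isometric inclusions of these spaces.

We represent each vertex of a subdivision $L$ by a nonzero vector on its ray. For $t\in L$, let $\mathrm{lk}(t)$ be the vertex set of its link, and put $\mathrm{st}(t)=t\cup\mathrm{lk}(t)$. For a linearly independent set $I$, let $[I]$ be the square root of its Gram determinant.

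Given a polynomial $V$ in variables $h_v$ and a set $t$ of indices, put $V_t=(\prod_{v\in t}\partial_v)V$. Let $\mathbf 1$ be the all-ones vector.

**Proposition 3.** *There are a subdivision $L$ of $K$, vectors representing its vertices, and a homogeneous polynomial $V$ of degree $n+1$ in variables indexed by these vertices, with the following properties.*

* **(V1)** *If $t\notin L$, then $V_t=0$. If $t\in L$, then $\mu_t:=V_t(\mathbf 1)>0$. For a chamber $c$, $V_c=\bar m(c)/[c]$.*
* **(V2)** *For nonempty $t\in L$ and $z\in E_{\kappa(t)}$, we have $\sum_{v\in\mathrm{st}(t)}\langle z,v\rangle\,\partial_vV_t=0$ identically.*
* **(V3)** *For nonempty $t\in L$ there is $x_t\in E_{\kappa(t)}$ with $\langle x_t,v\rangle=1$ for $v\in t$ and $\langle x_t,v\rangle<1$ for $v\in\mathrm{lk}(t)$.*

The inner products with $v$ are taken in $E_{\kappa(tv)}$.

*Proof.* **Step 1: sites.** Let $p\in|K|$. The points $x$ that lie in a common simplex with $p$ but satisfy $\kappa(p)\not\subset\kappa(x)$ form a compact set not containing $p$. Choose $0<c_p<1$ with $\langle p,x\rangle\le c_p$ on this set. The sets
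$$\{x\in|K|:\ \kappa(p)\subset\kappa(x),\ \langle p,x\rangle>c_p\}$$
form an open cover of $|K|$. Choose a finite subcover, with distinct centres $p_i$. By compactness it remains a cover when each $c_{p_i}$ is replaced by a slightly larger number $c_i$.

Choose the $c_i$ generically, as follows. For each linearly dependent set of centres lying in a common simplex, fix a nontrivial relation $\sum\alpha_ip_i=0$, and require $\sum\alpha_ic_i\ne0$. This excludes finitely many hyperplanes. Call the vectors $p_i/c_i$ *sites*.

For $0\ne x\in C_\kappa$, let $\psi(x)$ be the maximum of $\langle x,v\rangle$ over the sites $v\in C_\kappa$. Let $A(x)$ be the set of sites attaining it. Then

$$\psi(x)>|x|,\qquad A(x)\subset C_{\kappa(x)},\qquad A(x)\text{ is linearly independent}.\tag{3}$$

The first assertion is the covering property. The second follows from the first and the choice of $c_p$. The third follows from genericity, since $\langle x,p_i\rangle=\psi(x)c_i$ for the sites in $A(x)$. In particular, $\psi(x)$ and $A(x)$ do not depend on $\kappa$.

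**Step 2: the subdivision.** Put
$$P_\kappa=\{x\in C_\kappa:\ \langle x,v\rangle\le1\text{ for all sites }v\in C_\kappa\}.$$
By (3), this is a bounded polytope. It is defined by the site inequalities and the inequalities $\langle x,w\rangle\le0$, where $w$ runs over the outward unit normals to the walls of $C_\kappa$.

At any $x\in P_\kappa$, the normals of the active inequalities are linearly independent. This is clear at $x=0$. Elsewhere the active sites are independent and lie in $E_{\kappa(x)}$, while the active wall normals are independent and orthogonal to $E_{\kappa(x)}$. So $P_\kappa$ is simple, and every subset of an active set is the active set at a nearby point.

It follows that $L_\kappa=\{A(x):0\ne x\in C_\kappa\}\cup\{\emptyset\}$ is a simplicial complex. The cones spanned by its members belong to the normal fan of $P_\kappa$. They therefore form a simplicial fan contained in $C_\kappa$.

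This fan covers $C_\kappa$. Given $y\in C_\kappa$, maximize $\langle y,\cdot\rangle$ over $P_\kappa$. At a maximizer we can write $y=y_1+y_2$, where $y_1$ is a nonnegative combination of active sites and $y_2$ is a nonnegative combination of active wall normals. Since $y_1\perp y_2$, we get $|y_2|^2=\langle y,y_2\rangle\le0$. So $y=y_1$.

For a face $\kappa'\subset\kappa$, the subfan $L_{\kappa'}\subset L_\kappa$ has support $C_{\kappa'}$. It therefore contains every cone of $L_\kappa$ lying in $C_{\kappa'}$. Hence $L=\bigcup_\kappa L_\kappa$ is a subdivision of $K$, and each nonempty $t\in L$ equals $A(x_t)$ for some $x_t\in C_{\kappa(t)}$. Normalizing $\psi(x_t)=1$ gives (V3). Discard the sites that are not vertices of $L$; their inequalities are never active.

**Step 3: the polynomial.** Let $\kappa$ be a chamber of $K$. Perturb the inequalities of $P_\kappa$ to $\langle x,v\rangle\le h_v$ and $\langle x,w\rangle\le g_w$. We use two standard facts about simple polytopes (see [Sch, §5.1]).

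* Near $(h,g)=(\mathbf 1,0)$, the combinatorial type is constant and the volume is a homogeneous polynomial $W^\kappa(h,g)$ of degree $n+1$.
* Let $I$ be a set of normals, and let $F_I$ be the face on which their inequalities are active. If $F_I$ is empty, then $W^\kappa_I=0$ identically. Otherwise $W^\kappa_I=\mathrm{vol}_{n+1-|I|}(F_I)/[I]>0$ near $(\mathbf 1,0)$, where a point has volume $1$.

The second fact follows by iterating the formula for the derivative of the volume when one facet moves.

Define
$$V(h)=\sum_\kappa\bar m(\kappa)\,W^\kappa(h,0),$$
summing over the chambers of $K$. Then (V1) follows from Step 2 and the purity of $K$.

For (V2), only chambers $\kappa\supset\kappa(t)$ contribute to $V_t$. For such a chamber, invariance of volume under translation along $z$ gives
$$\sum_v\langle z,v\rangle\,\partial_vW^\kappa_t+\sum_w\langle z,w\rangle\,\partial_wW^\kappa_t=0.$$
If $\partial_wW_t^\kappa\ne0$, some point $x$ on the wall with normal $w$ has $t\subset A(x)$. By (3), that wall contains $t$, and hence contains $C_{\kappa(t)}$. So $\langle z,w\rangle=0$. The second sum therefore vanishes, and summing over $\kappa$ gives (V2). ∎

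## 5. An Alexandrov–Fenchel inequality with coefficients

Fix $L$ and $V$ as in Proposition 3, and let $Y$ be the lift of $L$.

For nonempty $t\in L$, let $\mathcal F_t$ be the space of equivariant maps from the set of lifts of $t$ to $\mathcal H$. Evaluation at a lift $\tau$ identifies $\mathcal F_t$ with the Hilbert space $\mathcal H^{\Gamma_\tau}$, and the resulting norm does not depend on $\tau$.

If $t\subset s$, each lift of $s$ has exactly one face over $t$. This gives compatible isometric inclusions $\mathcal F_t\subset\mathcal F_s$. Let $\pi_t$ denote orthogonal projection onto $\mathcal F_t$. All sums below are finite, even when $X$ is not locally finite.

Put $M^t_{uv}=\partial_u\partial_vV_t(\mathbf 1)$. For $f,g\in\bigoplus_{v\in\mathrm{st}(t)}\mathcal F_{tv}$, define

$$B_t(f,g)=\sum_{u,v\in\mathrm{st}(t)}M^t_{uv}\langle f_u,g_v\rangle,\qquad S_tf=\sum_{v\in\mathrm{st}(t)}\partial_vV_t(\mathbf 1)\,\pi_tf_v .$$

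By (V1), $M^t_{uv}=0$ unless $tuv\in L$, and in that case the inner product is taken in $\mathcal F_{tuv}$. Write $B_t(f)=B_t(f,f)$.

**Proposition 4.** *Let $t\in L$ be nonempty, and suppose $q:=n+1-|t|\ge2$. Then for all $f$,*
$$B_t(f)\le\frac{q-1}{q\,\mu_t}\,|S_tf|^2.\tag{4}$$

*Proof.* For a real vector $y=(y_v)$ and $\xi\in\mathcal F_t$, write $y\xi=(y_v\xi)_v$. For $z\in E_{\kappa(t)}$, put $z^*=(\langle z,v\rangle)_{v\in\mathrm{st}(t)}$. Differentiating (V2) shows that every $z^*\xi$ lies in the radical of $B_t$.

Let $b=\mathbf 1-x_t^*$. By (V3), $b$ vanishes on $t$ and is positive on $\mathrm{lk}(t)$. We claim that it suffices to prove:

> $(\ast)$ For every $f$ supported on $\mathrm{lk}(t)$, there is $\xi\in\mathcal F_t$ with $B_t(f-b\xi)\le0$.

Indeed, let $(z_u)_{u\in t}$ be the basis of $\mathrm{span}(t)$ dual to $t$. For any $f$, the vector $f-\sum_{u\in t}z_u^*f_u$ is supported on $\mathrm{lk}(t)$ and equals $f$ modulo the radical. Also $b\xi$ equals $\mathbf 1\xi$ modulo the radical. So $(\ast)$ gives, for every $f$, some $\xi$ with $B_t(f-\mathbf 1\xi)\le0$. Since $V_t$ is homogeneous of degree $q$, Euler's identity turns this into
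$$B_t(f)\le(q-1)\bigl(2\langle S_tf,\xi\rangle-q\mu_t|\xi|^2\bigr).$$
Completing the square gives (4).

We prove $(\ast)$ by induction on $q$. From now on, $f$ is supported on $\mathrm{lk}(t)$.

**The case $q=2$.** Here $t$ is a hinge. For $u\in\mathrm{lk}(t)$, let $\bar u$ be the component of $u$ orthogonal to $\mathrm{span}(t)$. For an edge $uv$ of the link, the angle between $\bar u$ and $\bar v$ is the dihedral angle $\theta_{uv}$. By (V1),
$$M^t_{uv}=\frac{\bar m(tuv)}{[t]\,|\bar u|\,|\bar v|\sin\theta_{uv}}.$$
Applying (V2) to the simplex $tu$ with $z=\bar u$ gives $|\bar u|^2M^t_{uu}=-\sum_{v\sim u}\langle\bar u,\bar v\rangle M^t_{uv}$. Setting $y_u=f_u/|\bar u|$, we obtain

$$B_t(f)=\frac1{[t]}\sum_{uv}\bar m(tuv)\,\frac{2\langle y_u,y_v\rangle-\cos\theta_{uv}\,(|y_u|^2+|y_v|^2)}{\sin\theta_{uv}}.\tag{5}$$

Fix a lift $\tau$ of $t$. For a vertex $\tilde u$ of $Y_\tau$ over $u$, put
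$$F(\tilde u)=y_u(\tau\tilde u)\in\mathcal H,\qquad\beta(\tilde u)=b_u/|\bar u|>0.$$
By regularity, the lifts $\tilde c\supset\tau$ of a given chamber $c\supset t$ form one $\Gamma_\tau$-orbit. Its size is $|\Gamma_\tau|/|\Gamma_{\tilde c}|$. So (1), (2) and (5) give
$$B_t(f)=\frac{\mathcal E(\hat F)}{[t]\,|\Gamma_\tau|},$$
where $\mathcal E$ is computed on $Y_\tau$.

The function $\hat F$ is $\Gamma_\tau$-equivariant, and $\hat\beta$ is positive. So $\int\hat F/\int\hat\beta$ is a $\Gamma_\tau$-fixed vector, and it equals $\xi(\tau)$ for some $\xi\in\mathcal F_t$. The function associated with $f-b\xi$ is $\hat F-\hat\beta\,\xi(\tau)$, which has mean zero. Since $\Lambda(Y_\tau)\ge1$ by Lemma 2, we get $B_t(f-b\xi)\le0$.

**The case $q\ge3$.** Euler's identity and (V2) give

$$(q-2)M^t_{uv}=\sum_{w\in\mathrm{lk}(t)}b_wM^{tw}_{uv},\qquad\sum_{u\in\mathrm{lk}(t)}M^t_{uw}b_u=(q-1)\mu_{tw}\quad(w\in\mathrm{lk}(t)).\tag{6}$$

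We also write $f$ for its restriction to $\mathrm{st}(tw)$, using the inclusions $\mathcal F_{tu}\subset\mathcal F_{twu}$.

Put $\omega_w=(q-1)\mu_{tw}/b_w>0$. On $\bigoplus_{w\in\mathrm{lk}(t)}\mathcal F_{tw}$, define
$$\langle f,g\rangle_\omega=\sum_w\omega_w\langle f_w,g_w\rangle,\qquad(Tf)_w=\frac{S_{tw}f}{\omega_w}.$$
Since $S_{tw}f=\sum_uM^t_{uw}\pi_{tw}f_u$, we have $\langle Tf,g\rangle_\omega=B_t(f,g)$. So $T$ is bounded and self-adjoint.

The first identity in (6) and the inductive hypothesis (4) for $tw$ give
$$\langle Tf,f\rangle_\omega=\frac1{q-2}\sum_wb_wB_{tw}(f)\le\sum_w\frac{|S_{tw}f|^2}{\omega_w}=\|Tf\|_\omega^2 .$$
Thus $T\le T^2$. The second identity in (6) gives

$$\|f\|_\omega^2-B_t(f)=\sum_{uw}\mu_{tuw}\,b_ub_w\left|\frac{f_u}{b_u}-\frac{f_w}{b_w}\right|^2,\tag{7}$$

where the sum is over the edges of the link. Thus $T\le1$, and the spectrum of $T$ lies in $(-\infty,0]\cup\{1\}$.

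Suppose $Tg=g$, and fix a lift $\tau$ of $t$. By (7), the function $\tilde u\mapsto g_u(\tau\tilde u)/b_u$ takes equal values at adjacent vertices of $Y_\tau$. This link is connected, so the function is constant. By equivariance its value is $\Gamma_\tau$-fixed. Hence $g=b\xi$ for some $\xi\in\mathcal F_t$.

Now take $g$ to be the orthogonal projection of $f$ onto $\ker(T-1)$. The spectral theorem gives $B_t(f-g)\le0$, which is $(\ast)$. ∎

## 6. Proof of Theorem A(1)

By regularity, an equivariant $j$-cochain on $Y$ is the same as an alternating function $\phi$ on the ordered $j$-simplices $s$ of $L$, with $\phi(s)\in\mathcal F_s$. These cochains form a Hilbert space $C^j$ with
$$\|\phi\|^2=\sum_s\mu_s|\phi(s)|^2,$$
where each unordered simplex is counted once. The coboundary $d$ is bounded.

Let $1\le j\le n-1$. For each $(j-1)$-simplex $t$, fix an ordering. Define $(\phi_t)_v=\phi(v,t)$ for $v\in\mathrm{lk}(t)$, and $(\phi_t)_v=0$ for $v\in t$. For $\chi\in C^{j-1}$ we have
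$$\langle d\chi,\phi\rangle=\sum_t\sum_{v\in\mathrm{lk}(t)}\mu_{tv}\langle\chi(t),\phi(v,t)\rangle.$$
Hence $S_t\phi_t=\mu_t\,(d^*\phi)(t)$.

We claim that

$$\|d\phi\|^2+\sum_tB_t(\phi_t)=(n-j)\|\phi\|^2.\tag{8}$$

Two distinct $j$-faces of a $(j+1)$-simplex have the form $tu$ and $tv$. Since $d\phi(u,v,t)=\phi(v,t)-\phi(u,t)+\cdots$, this pair contributes $-2\mu_{tuv}\langle\phi(u,t),\phi(v,t)\rangle$ to $\|d\phi\|^2$. It contributes the opposite amount to $B_t(\phi_t)$. So all cross terms cancel.

The coefficient of $|\phi(s)|^2$ in $\|d\phi\|^2$ is $\sum_{v\in\mathrm{lk}(s)}\partial_vV_s(\mathbf 1)$. Its coefficient in $\sum_tB_t(\phi_t)$ is
$$\sum_{v\in s}M^{s\setminus v}_{vv}=\sum_{v\in s}\partial_vV_s(\mathbf 1).$$
The polynomial $V_s$ has degree $n-j$ and involves only the variables in $\mathrm{st}(s)$. By Euler's identity, the two coefficients add up to $(n-j)\mu_s$. This proves (8).

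Apply Proposition 4 with $q=n-j+1\ge2$ to each term of (8). This gives
$$(n-j)\|\phi\|^2\le\|d\phi\|^2+\frac{n-j}{n-j+1}\,\|d^*\phi\|^2 .$$
So $d^*$ is bounded below on the closed subspace $Z^j$ of cocycles. A bounded operator between Hilbert spaces whose adjoint is bounded below is surjective. Hence $d:C^{j-1}\to Z^j$ is onto, and $H^j(Y,\rho)=0$. Lemma 2 gives $H^j(X,\rho)=0$. ∎

## 7. Proof of Theorem A(2) and A(3)

We return to the original complex $X$. The hypothesis of (3) always holds for $\ell=1$, so we assume it throughout.

For $0\le p\le r$, let $D_p$ be the subcomplex of the barycentric subdivision $X'$ spanned by the barycentres of simplices of dimension at least $p$. The complex $D=D_r$ is a version of the core used in [DJ]. The group $\Gamma$ acts on it with compact open stabilizers and finitely many orbits.

Let $p<r$. A simplex of $D_p$ outside $D_{p+1}$ is a chain whose least member is a $p$-simplex $\sigma$. The rest of the chain is a possibly empty simplex of $(X_\sigma)'$. So there is an equivariant isomorphism

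$$C_*(D_p,D_{p+1})\cong\bigoplus_{\dim\sigma=p}\widetilde C_{*-1}\bigl((X_\sigma)'\bigr).\tag{9}$$

**Homology of $D$.** By (9) and the hypothesis, $H_{i+1}(D_p,D_{p+1};\mathbb R)=0$ for $i<\ell$. So $\widetilde H_i(D_{p+1};\mathbb R)$ injects into $\widetilde H_i(D_p;\mathbb R)$. Since $D_0=X'$, we get

$$\widetilde H_i(D;\mathbb R)=0\qquad(i<\ell).\tag{10}$$

In particular $D$ is connected, and so $\Gamma$ is compactly generated.

**Equivariant cohomology of $D$.** Let $\dim\sigma=p<r$. The group $G_\sigma$ is open in $\Gamma$, hence unimodular. Its action on $X_\sigma$, with the inherited weights, is admissible with parameters $n-p-1\ge2$ and $r-p-1$.

The natural spherical metric on $X_\sigma$ satisfies (S), because its hinge links are hinge links of $X$. By part (1), Lemma 2 and connectedness, the reduced $G_\sigma$-equivariant cohomology of $(X_\sigma)'$ vanishes in degrees at most $n-p-2$.

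By (9), $H^i(D_p,D_{p+1};\rho)=0$ for $i\le n-p-1$, and in particular for $i\le n-r$. So $H^j(D_p,\rho)\to H^j(D_{p+1},\rho)$ is onto for $j\le n-r-1$. Part (1) for $D_0=X'$ now gives

$$H^j(D,\rho)=0\qquad(1\le j\le n-r-1).\tag{11}$$

**Comparison with $\Gamma$.** Choose a compact open subgroup $U$. Let $Q_i=\mathbb R[(\Gamma/U)^{i+1}]$, with the usual boundary. This is a resolution of $\mathbb R$, and $\mathrm{Hom}_\Gamma(Q_*,\mathcal H)$ computes $H_c^*(\Gamma,\rho)$ [Gu, Ch. III].

Both $Q_i$ and $C_i(D;\mathbb R)$ are permutation modules with compact open stabilizers. By averaging, they are projective among the real $\Gamma$-modules in which every vector has an open stabilizer.

The comparison lemma therefore gives an augmentation-preserving equivariant chain map $\beta:C_*(D)\to Q_*$. By (10), it also gives such a map $\alpha:Q_*\to C_*(D)$ in degrees at most $\ell$. In those degrees there is an equivariant homotopy $h$ with $\beta\alpha-1=\partial h+h\partial$.

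Let $\phi:Q_j\to\mathcal H$ be an equivariant cocycle, with $1\le j\le\ell$. By (11), $\phi\beta=\chi\partial$ for some equivariant $\chi$. Then
$$\phi=\phi\beta\alpha-\phi h\partial=(\chi\alpha-\phi h)\partial$$
is a coboundary. This proves (3).

The case $\ell=1$ gives $H^1_c(\Gamma,\rho)=0$ for all $\rho$. For a $\sigma$-compact group this is equivalent to property (T), by the Delorme–Guichardet theorem [BHV, §2.12]. This proves (2). ∎

## 8. Sharpness

**The constant $1$ is optimal in every dimension and degree.** Let $\mathbb Z^n$ act on a periodic triangulation $X$ of $\mathbb R^n$, with $m\equiv1$. Every hinge has $\Lambda=1$, but $H^j(X,\rho)\ne0$ for trivial $\rho$ and all $0\le j\le n$. So (E) requires strict inequality.

The spherical perturbations of Section 2 have all values of $\Lambda$ arbitrarily close to $1$. So the constant in (S) cannot be lowered. The equilateral tiling of the plane shows that $\pi$ is optimal in Corollary D.

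**The range of degrees in (3) is optimal for all $n$ and $r$.** Put $N=n-r$, and choose a prime $p>n^2$. Let $\Gamma=\mathrm{SL}_{N+1}(\mathbb Q_p)$, with Bruhat–Tits building $\mathcal B$. Let $X$ be the join of $\mathcal B$ with a fixed simplex on $r$ vertices, and take $m\equiv 1$.

Every $r$-simplex contains a vertex of $\mathcal B$, so the action is admissible. The complex $X$, and the link of each simplex of dimension less than $r$, is either a cone or $\mathcal B$. All of these are contractible.

Each hinge link is a complete bipartite graph or the incidence graph of a projective plane of order $p$. So $\nu\le\sqrt p/(p+1)<1/n$, and Corollary B applies with $k=n-1$ and $a\equiv1$. However, $H_c^{n-r}(\Gamma,\mathrm{St})\ne0$ for the unitary Steinberg representation [BW, Ch. X].

## References

[BHV] B. Bekka, P. de la Harpe, A. Valette, *Kazhdan's Property (T)*, Cambridge, 2008.

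[BL] P. Brändén, J. Leake, *Lorentzian polynomials on cones*, arXiv:2304.13203.

[BS] U. Bader, R. Sauer, *Higher property T and below-rank phenomena of lattices*, arXiv:2511.20192.

[BŚ] W. Ballmann, J. Świątkowski, *On $L^2$-cohomology and property (T) for automorphism groups of polyhedral cell complexes*, Geom. Funct. Anal. 7 (1997).

[BW] A. Borel, N. Wallach, *Continuous Cohomology, Discrete Subgroups, and Representations of Reductive Groups*, 2nd ed., AMS, 2000.

[Ch] J. Cheeger, *A vanishing theorem for piecewise constant curvature spaces*, Lecture Notes in Math. 1201 (1986).

[CL] X. Chen, K. Liu, *Spectral gap of down-up walks via trickle-down: a simplified and sharpened analysis*, arXiv:2609.19514.

[DJ] J. Dymara, T. Januszkiewicz, *Cohomology of buildings and their automorphism groups*, Invent. Math. 150 (2002).

[DM1] G. Daskalopoulos, C. Mese, *Harmonic maps from a simplicial complex and geometric rigidity*, J. Differential Geom. 78 (2008).

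[DM2] G. Daskalopoulos, C. Mese, *Fixed point and rigidity theorems for harmonic maps into NPC spaces*, Geom. Dedicata 141 (2009).

[EJ] M. Ershov, A. Jaikin-Zapirain, *Property (T) for noncommutative universal lattices*, Invent. Math. 179 (2010).

[Ga] H. Garland, *$p$-adic curvature and the cohomology of discrete subgroups of $p$-adic groups*, Ann. of Math. 97 (1973).

[GO] Z. Grinbaum-Reizis, I. Oppenheim, *Curvature criterion for vanishing of group cohomology*, Groups Geom. Dyn. 16 (2022); arXiv:1912.05839.

[Gu] A. Guichardet, *Cohomologie des groupes topologiques et des algèbres de Lie*, CEDIC, 1980.

[Ka] M. Kassabov, *Subspace arrangements and property T*, Groups Geom. Dyn. 5 (2011).

[LLO] J. Leake, K. Lindberg, S. Oveis Gharan, *Optimal trickle-down theorems for path complexes via $\mathcal C$-Lorentzian polynomials*, arXiv:2503.01005.

[Ma] B. Marchionna, *Higher properties T and finiteness properties for twin building lattices*, arXiv:2611.10101.

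[NOR] L. Nowak, P. O'Melveny, D. Ross, *Mixed volumes of normal complexes*, arXiv:2301.05278.

[O1] I. Oppenheim, *Vanishing of cohomology and property (T) for groups acting on weighted simplicial complexes*, arXiv:1110.5724.

[O2] I. Oppenheim, *Two approaches towards property (T) for groups acting on simplicial complexes*, arXiv:1111.1385.

[O3] I. Oppenheim, *Property (T) for groups acting on affine buildings*, arXiv:2410.05716.

[Sch] R. Schneider, *Convex Bodies: The Brunn–Minkowski Theory*, 2nd ed., Cambridge, 2014.

[SvH] Y. Shenfeld, R. van Handel, *Mixed volumes and the Bochner method*, Proc. Amer. Math. Soc. 147 (2019).

[vB] J. von Below, *A characteristic equation associated to an eigenvalue problem on $c^2$-networks*, Linear Algebra Appl. 71 (1985).

[Z] A. Żuk, *La propriété (T) de Kazhdan pour les groupes agissant sur les polyèdres*, C. R. Acad. Sci. Paris 323 (1996).
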